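\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[textwidth=158mm,textheight=243mm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Tree}{\mathcal T}
\newcommand{\m}{\mathfrak m}

\title[Diagonal coinvariants in positive characteristic]
{Diagonal coinvariants in positive characteristic: tree bases and the
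range of Haiman's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A50, 05E10; Secondary 05C05, 13A35}
\keywords{diagonal coinvariants, modular invariant theory, polarized
power sums, labelled trees, Frobenius powers}

\begin{document}

\begin{abstract}
We prove Haiman's $(n+1)^{n-1}$ theorem, including its bigraded
character, in every characteristic $p>n$. Labelled trees index an
explicit basis of the diagonal coinvariant ring over $\Z[1/n!]$.
For all $n$ and $p$ we compute the dimension, the components and the
multiplicities of the scheme defined by the polarized power sums.

At $n=p$ the coinvariant ring has dimension $p^p$, and is a graded
form of the sign-twisted tensor power $(K^p)^{\otimes p}$.
Haiman's formula fails whenever $p$ divides a binomial coefficient
$\binom nk$. For each $n$ this decides the validity of the formula
at all primes with at most one exception, the largest prime factor
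of $n+1$.
\end{abstract}
\maketitle

\section{Introduction}

Haiman's $(n+1)^{n-1}$ theorem \cite{Haiman}, conjectured in
\cite{Haiman94}, computes the diagonal coinvariant ring of $S_n$ in
characteristic zero. The ring is defined over the integers, so for
each $n$ the answer persists outside a finite set of primes. The
problem studied here is to find that set and to describe what happens
on it. We prove that it contains no prime greater than $n$, and that
it contains all primes up to $n$ with at most one exception.

Invariants and polarized power sums generate different ideals when
$p\le n$. For the power sums we extend Haiman's formula to every rank
and every characteristic. For the invariants we compute the first
modular rank exactly.

\subsection{Haiman's theorem in characteristic greater than $n$}

Let $R$ be a commutative ring and write $z_i=(x_i,y_i)$. The group
$S_n$ permutes the labels $i\in[n]$ in
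$P_n(R)=R[x_1,y_1,\ldots,x_n,y_n]$. Define
\[
 D_n(R)=P_n(R)/\langle P_n(R)^{S_n}_+\rangle,\qquad
 E_n(R)=P_n(R)\Big/\Big\langle\sum_{i=1}^n x_i^ky_i^l:k+l>0\Big\rangle.
\]
We use Haiman's theorem \cite{Haiman} in the following form:
$D_n(\Q)$ has dimension $(n+1)^{n-1}$ and bigraded Frobenius
character $\nabla e_n$.

Throughout, $K$ is a field of characteristic $p>0$, and $c_p$ is the
largest power of $p$ dividing a positive integer $c$. Let $\Tree_n$
be the set of trees on $\{0,\ldots,n\}$, rooted at $0$. For $i\in[n]$,
let $c(T,i)$ count the descendants of $i$ in $T$, including $i$.

\begin{maintheorem}[Tree bases and the dimension bound]
\label{thm:intro-trees}
The ring $D_n(\Z[1/n!])$ is a free $\Z[1/n!]$-module with basis the
polynomials $b_T$, $T\in\Tree_n$, of \eqref{eq:tree-basis}.
In every positive characteristic,
\begin{equation}\label{eq:intro-bound}
 (n+1)^{n-1}\le\dim_K D_n(K)
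 \le\sum_{T\in\Tree_n}\prod_{i=1}^n c(T,i)_p
 \le(n!)_p\,(n+1)^{n-1}.
\end{equation}
If $p>n$, then $D_n(K)=E_n(K)$ has dimension $(n+1)^{n-1}$ and
bigraded Frobenius character $\nabla e_n$.
\end{maintheorem}

The closest earlier work is the monomial basis of Carlsson and
Oblomkov \cite[Theorem~B]{CO}. Over $\mathbb C$, they use affine
Springer fibers and Haiman's results to identify the layers of the
descent filtration, whose dimensions are products of the
Haglund--Loehr schedule numbers \cite{HL}. We use essentially the
same filtration, but derive relations on its layers directly over
$\Z$. The upper bounds in \eqref{eq:intro-bound} therefore need no
geometry. In positive characteristic, Church--Ellenberg--Farb--Nagpal
\cite{CEFN} proved eventual polynomiality of the dimension in each
fixed bidegree, and Bezrukavnikov--Finkelberg--Ginzburg \cite{BFG}
related Cherednik algebras to the Hilbert scheme.

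\subsection{Power sums in every characteristic}

Once $n\ge p$, a group of $p$ coincident points contributes zero to
every power sum. The ring $E_n(K)$ then has positive Krull dimension,
and multiplicity takes the place of vector-space dimension.

\begin{maintheorem}[The power-sum scheme]\label{thm:intro-power-sums}
Write $n=kp+b$ with $0\le b<p$. The scheme $\Spec E_n(K)$ has
\[
 \frac{n!}{k!\,(p!)^k\,b!}
\]
irreducible components. Each is supported on a linear space of
dimension $2k$ and has multiplicity
\[
 p^{k(p-2)}(b+1)^{b-1}.
\]
\end{maintheorem}

The case $k=0$ is Haiman's dimension formula.

\subsection{The first modular rank}

The ring $D_n(K)$ remains finite dimensional for all $n$. When $n$
is a power of $p$, infinitesimal translations split off one label.

\begin{maintheorem}[The $p^p$ theorem]\label{thm:intro-translation}
For every power $q>1$ of $p$, there is an isomorphism of bigraded
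algebras
\[
 D_q(K)\cong D_{q-1}(K)\otimes K[X,Y]/(X^q,Y^q).
\]
In particular $\dim D_q(K)\ge q^q$. For $q=p$ one has
$\dim D_p(K)=p^p$ and
\[
 \Hilb(D_p(K);s,t)
 =\frac{(1-s^p)(1-t^p)}{(1-s)(1-t)}\,\Hilb(D_{p-1}(\Q);s,t).
\]
Moreover $D_p(K)\otimes\sgn\cong\gr\,(K^p)^{\otimes p}$ for an
explicit $S_p$-stable filtration.
\end{maintheorem}

Thus the ratio to Haiman's number exceeds $q/e$ in rank $q$, and the
last bound in \eqref{eq:intro-bound} is sharp within a factor $e$ in
rank $p$. The filtration follows the idea of Gordon's construction
\cite{Gordon}, with the Weyl algebra in place of the rational
Cherednik algebra.

\subsection{The binomial obstruction and the remaining primes}

Ercan's first-parabolic theorem \cite[Theorem~9.1]{Ercan} shows that
one label generates the jet algebra $K[X,Y]/(X,Y)^n$ when $n!$ is
invertible. We determine this subalgebra in all characteristics.

\begin{maintheorem}[One-label algebras and failure of the formula]
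\label{thm:intro-binomial}
The kernel of $K[X,Y]\to D_n(K)$, $(X,Y)\mapsto z_1$, is
\[
 \mathfrak a_n=\Big\langle\binom nk X^kY^{n-k}:0\le k\le n\Big\rangle.
\]
Furthermore,
\[
 \dim D_n(K)\ge(n+1)^{n-1}+\dim\bigl((X,Y)^n/\mathfrak a_n\bigr).
\]
Hence Haiman's formula fails unless $n+1=ap^j$ with $1\le a<p$
and $j\ge0$.
\end{maintheorem}

For fixed $p$, the formula can therefore hold in only $O(\log M)$
ranks $n\le M$. For fixed $n$, a prime $p\le n$ escapes
Theorem~\ref{thm:intro-binomial} only if it is the largest prime
factor of $n+1$.

These results fall short of a complete classification for $D_n(K)$.
Among the pairs with $p\le n$ and $n+1=ap^j$, $a<p$, we decide only
$(n,p)=(3,2)$, where the formula holds
(Proposition~\ref{prop:rank-three}). We expect it to hold for all of
them, but have no proof. The first undecided pairs are $(5,3)$,
$(7,2)$ and $(8,3)$.

\subsection{Reading routes}

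Section~\ref{sec:norms} supplies the integral identities used
throughout, and Section~\ref{sec:trees} turns them into the tree
bound. Sections~\ref{sec:power-sums} and~\ref{sec:translation} apply
that bound in ranks below $p$ and may be read in either order.
Section~\ref{sec:frobenius} depends only on Section~\ref{sec:norms}.
Appendix~\ref{app:rank-three} treats rank three in characteristic two.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Norm identities and label elimination}\label{sec:norms}

Traces do not generate the invariants over $\Z$, so we work with
norms. The first two lemmas are standard facts about multisymmetric
functions; see \cite{Vaccarino}. The elimination identity that
follows them removes any prescribed set of labels from a relation.

\begin{lemma}[The norm description]\label{lem:norm}
Let $S$ be a commutative $R$-algebra. Points $z_1,\ldots,z_n\in S^2$
define a map $D_n(R)\to S$ if and only if
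\begin{equation}\label{eq:norm}
 \prod_{i=1}^nF(z_i)=F(0)^n
\end{equation}
for every polynomial $F(X,Y)$ over every commutative $S$-algebra.
It suffices to test polynomials with independent indeterminate
coefficients. Also $D_n(R)=D_n(\Z)\otimes R$.
\end{lemma}

\begin{proof}
Take $F=\sum_m\gamma_m\,m$, where $m$ runs over a finite set of
monomials containing $1$ and the $\gamma_m$ are indeterminates. The
coefficient of $\gamma_{m_1}\cdots\gamma_{m_n}$ in $\prod_iF(z_i)$
is the sum of the distinct monomials in the $S_n$-orbit of
$m_1(z_1)\cdots m_n(z_n)$. Over every ring these orbit sums form a
basis of the invariants, and only the coefficient of $\gamma_1^n$
has degree zero. This proves the criterion for indeterminate
coefficients and the base change. Specializing the coefficients
gives all $F$.
\end{proof}

Apply \eqref{eq:norm} to $F=w-sX-tY$, and then substitute
$w=sx_i+ty_i$. The result is
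\begin{equation}\label{eq:cayley-hamilton}
 (sx_i+ty_i)^n=0\qquad\text{in }D_n(\Z)[s,t].
\end{equation}
In particular $x_i^n=y_i^n=0$, so $D_n(\Z)$ is a finitely generated
abelian group. Its rank is $(n+1)^{n-1}$ by Haiman's theorem.
Writing $\Theta_n$ for its torsion subgroup, we obtain
\begin{equation}\label{eq:torsion}
 \dim D_n(K)=(n+1)^{n-1}+\dim(\Theta_n\otimes K).
\end{equation}

\begin{lemma}\label{lem:traces}
If $n!$ is invertible in $R$, then $E_n(R)=D_n(R)$.
\end{lemma}

\begin{proof}
Let $m_1,\ldots,m_r$ be nonconstant monomials, with $1\le r\le n$.
Sum $m_1(z_{i_1})\cdots m_r(z_{i_r})$ over pairwise distinct labels.
By M\"obius inversion on set partitions, the sum is an integer
polynomial in the power sums without constant term. It also equals
the corresponding orbit sum times a divisor of $r!$.
\end{proof}

For $S\subseteq[n]$, write $y_S=\prod_{k\in S}y_k$.

\begin{proposition}[Elimination of a set of labels]
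\label{prop:elimination}
Let $A\subseteq[n]$ and $g(X)=\prod_{j\in A}(X-x_j)$. For every
$m\ge0$, the following identity holds in $D_n(\Z)[t]$:
\begin{equation}\label{eq:elimination}
 \sum_{\substack{S\subseteq[n]\setminus A\\|S|=m}}
 y_S\Big(\prod_{k\in S}\bigl(1+tg(x_k)\bigr)-1\Big)=0.
\end{equation}
\end{proposition}

\begin{proof}
Over $D_n(\Z)[t,u]$, put
\[
 F(X,Y)=1+t\,g(X)\,uY\sum_{l=0}^{n-1}(-uY)^l.
\]
Then $F(0)=1$, and $F(z_j)=1$ for $j\in A$. Since $y_k^n=0$, we have
\[
 (1+uy_k)F(z_k)=1+uy_k\bigl(1+tg(x_k)\bigr).
\]
Multiplying \eqref{eq:norm} by $\prod_{k\notin A}(1+uy_k)$ gives
\[
 \prod_{k\notin A}\Big(1+uy_k\bigl(1+tg(x_k)\bigr)\Big)
 =\prod_{k\notin A}(1+uy_k).
\]
Compare coefficients of $u^m$.
\end{proof}

\section{Tree straightening and the dimension bound}\label{sec:trees}

We filter first by monomials in $y$. Elimination supplies one
relation for each label on every layer. Taken in a suitable order,
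these relations split into linear factors, and a choice of one
factor from each is a tree.

\subsection{Relations on the monomial layers}

For $a,b\in\Z_{\ge0}^n$ of equal sum, write $b\prec a$ if
$\sum b_k^2<\sum a_k^2$, or if these sums agree and $b$ is
lexicographically smaller than $a$. This is a variant of the
Garsia--Stanton descent order \cite{GS,CO}. Set
\[
 D_{\prec a}=\sum_{b\prec a}R[x]\,y^b\subseteq D_n(R),\qquad
 G_a=(R[x]\,y^a+D_{\prec a})/D_{\prec a}.
\]
Each $y$-homogeneous part of $D_n(R)$ has a finite filtration whose
layers are the cyclic $R[x]$-modules $G_a$.

Fix $a$ and put $N=n+1$. Adjoin a label $0$, with $a_0=-1$ and
$x_0=0$. As in the encoding of parking functions by affine
permutations \cite{GMV}, assign to each label the integer
\[
 \kappa(i)=i-Na_i\qquad(0\le i\le n).
\]
These integers are distinct modulo $N$, and $\kappa(0)=N$ is the
largest. For $i\in[n]$ define
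\[
 U_i=\{k:\kappa(k)\le\kappa(i)\},\qquad
 A_i=\{j:0<\kappa(j)-\kappa(i)<N\},\qquad
 g_i(X)=\prod_{j\in A_i}(X-x_j).
\]
Thus $U_i\subseteq[n]$, and
\begin{equation}\label{eq:parents}
 j\in A_i\quad\Longleftrightarrow\quad
 (j>i\text{ and }a_j=a_i)\ \text{ or }\ (j<i\text{ and }a_j=a_i-1).
\end{equation}
The sizes $|A_i|$ are the schedule numbers of \cite{HL}.

\begin{lemma}[The layer relations]\label{lem:layer}
For every $i\in[n]$, all coefficients in $t$ of
\begin{equation}\label{eq:layer}
 \prod_{k\in U_i}\bigl(1+tg_i(x_k)\bigr)-1
\end{equation}
annihilate $G_a$.
\end{lemma}

\begin{proof}
If $a_i=0$, then $0\in A_i$ and $U_i\cup A_i=\{0,\ldots,n\}$.
Equation~\eqref{eq:norm} for $F=1+tg_i(X)$ shows that
\eqref{eq:layer} is already zero in $D_n(R)[t]$.

Suppose $r=a_i\ge1$. Then $A_i\subseteq[n]$. Put $U=U_i$ and
$L=[n]\setminus(U\cup A_i)$. The definition of $\kappa$ gives
\begin{align*}
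 k\in U&\ \Longrightarrow\ a_k\ge r,
       &&\text{with equality only if }k\le i,\\
 l\in L&\ \Longrightarrow\ a_l\le r-1,
       &&\text{with equality only if }l>i.
\end{align*}
In particular $y_U$ divides $y^a$. Multiply \eqref{eq:elimination},
with $A=A_i$ and $m=|U|$, by $y^a/y_U$. The term $S=U$ is $y^a$
times \eqref{eq:layer}. We show that the other terms belong to
$D_{\prec a}[t]$.

Such a term has $S=(U\setminus V)\cup W$, where $V\subseteq U$ and
$W\subseteq L$ have the same positive size. Its $y$-exponent $b$
arises from $a$ by subtracting one on $V$ and adding one on $W$.
Hence
\[
 \sum_k a_k^2-\sum_k b_k^2
 =2\sum_{k\in V}(a_k-r)+2\sum_{l\in W}(r-1-a_l)\ge0.
\]
If equality holds, every label in $V$ is at most $i$ and every label
in $W$ exceeds $i$. The first position where $b$ and $a$ differ then
lies in $V$, where $b$ is smaller. In both cases $b\prec a$.
\end{proof}

The coefficient of $t$ in \eqref{eq:layer} has the form of the
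Hessenberg relations of \cite{AHHM}. Relations of this kind also
govern the Solomon--Terao algebras used for superspace coinvariants
in \cite{ACKMR}. We need the higher coefficients only when $p\le n$.

\subsection{Splitting a layer into trees}

A \emph{parent map} for $a$ is a choice of $\pi(i)\in A_i$ for every
$i\in[n]$. Since $\pi$ strictly increases $\kappa$, its edges form
a tree rooted at $0$. Conversely, let $\pi$ be the parent function
of any $T\in\Tree_n$. By \eqref{eq:parents}, it is a parent map for
$a$ exactly when
\[
 a_i=\begin{cases}
 a_{\pi(i)}+1,&\pi(i)<i,\\
 a_{\pi(i)},&\pi(i)>i.
 \end{cases}
\]
Starting from $a_0=-1$, this recursion has a unique solution $a(T)$.
It is nonnegative on $[n]$, because the children of $0$ receive the
value zero. Thus pairs $(a,\pi)$ correspond bijectively to trees.
With $\kappa$ computed from $a(T)$, set
\begin{equation}\label{eq:tree-basis}
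 b_T=y^{a(T)}\prod_{i=1}^n\
     \prod_{j:\ \kappa(i)<\kappa(j)<\kappa(\pi(i))}(x_i-x_j).
\end{equation}

\begin{theorem}[Tree straightening]\label{thm:straightening}
The polynomials $b_T$ span $D_n(\Z[1/n!])$. The vector space
$D_n(K)$ is spanned by $\sum_{T\in\Tree_n}\prod_i c(T,i)_p$ elements.
\end{theorem}

\begin{proof}
Put $\epsilon(c)=1$ when $R=\Z[1/n!]$, and $\epsilon(c)=c_p$ when
$R=K$. For $1\le c\le n$, the integer $\binom c{\epsilon(c)}$ is a
unit in $R$; over $K$ this follows from Lucas's theorem.

Fix $a$ and list $[n]$ as $i_1,\ldots,i_n$ in increasing order of
$\kappa$. We refine a filtration of $G_a$ in $n$ steps, starting
with the single layer $G_a$. After step $r$, every layer will be a
cyclic $R[x]$-module marked by choices $\pi(i_s)\in A_{i_s}$ for
$s\le r$, and annihilated by
\[
 J_\pi=\langle x_{i_s}-x_{\pi(i_s)}:s\le r\rangle.
\]
Zero layers are allowed.

Let $M$ be a layer after step $r-1$, with marking $\pi$, and put
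$i=i_r$. Starting at any $k\in U_i$, apply $\pi$ for as long as it
is defined. The path ends at a label $j$ with
$\kappa(j)\ge\kappa(i)$, and $x_k\equiv x_j$ modulo $J_\pi$.
If $j\ne i$, then $j=\pi(k')$ for some $k'$ with
$\kappa(k')<\kappa(i)$. Therefore
\[
 \kappa(i)<\kappa(j)<\kappa(k')+N<\kappa(i)+N.
\]
In that case $j\in A_i$, so $g_i(x_k)\equiv0$ modulo $J_\pi$.

Let $c$ count the $k\in U_i$ whose path ends at $i$, including $i$
itself. Modulo $J_\pi$, the expression \eqref{eq:layer} becomes
\[
 \bigl(1+tg_i(x_i)\bigr)^c-1.
\]
By Lemma~\ref{lem:layer}, its coefficient of $t^{\epsilon(c)}$
annihilates $M$. Hence $g_i(x_i)^{\epsilon(c)}M=0$.

Write this power as $\ell_1\cdots\ell_w$, where each factor is
$x_i-x_j$ with $j\in A_i$, ordered by $\kappa(j)$. The submodules
$\ell_1\cdots\ell_hM$, $0\le h\le w$, filter $M$. If $m$ generates
$M$, the $h$th quotient is generated by $\ell_1\cdots\ell_{h-1}m$
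and annihilated by $\ell_h=x_i-x_j$. Mark it by $\pi(i)=j$.
Each $j\in A_i$ is used exactly $\epsilon(c)$ times. When $A_i$ is
empty, $g_i=1$ and $M=0$. This completes step $r$.

All descendants of $i$ lie in $U_i$, so $c=c(T,i)$ for every tree
$T$ completing the marking. After step $n$, a tree with $a(T)=a$
therefore marks $\prod_i\epsilon(c(T,i))$ layers. Each of its paths
ends at $0$, so $J_\pi=(x_1,\ldots,x_n)$ and these layers are cyclic
$R$-modules. When $\epsilon=1$, the generator constructed for $T$ is
the class of $b_T$. Summing over $a$ proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-trees}]
Cayley's formula gives $|\Tree_n|=(n+1)^{n-1}$. The $b_T$ span
$D_n(\Q)$, which has this dimension, so they are independent over
$\Q$. Being a spanning set, they form a basis over $\Z[1/n!]$.

The first two inequalities in \eqref{eq:intro-bound} follow from
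\eqref{eq:torsion} and Theorem~\ref{thm:straightening}. The quotient
$n!/\prod_i c(T,i)$ is an integer, since it counts the increasing
labellings of the rooted forest $T\setminus\{0\}$. This gives the
third inequality.

For $p>n$, Lemma~\ref{lem:traces} identifies $E_n(K)$ with $D_n(K)$.
Each bigraded part of $D_n(\Z_{(p)})$ is free, and $\Z_{(p)}[S_n]$
is a product of matrix algebras over $\Z_{(p)}$. A Specht
multiplicity is the rank of the image of a primitive idempotent.
It is thus the same over $K$ and over $\Q$.
\end{proof}

\begin{example}
For $n=2$, the paths $1\to2\to0$ and $2\to1\to0$ give $1$ and
$y_2$, and the star gives $x_1-x_2$. These form a basis over
$\Z[1/2]$. In characteristic two the ring is
$K[x_1,y_1]/(x_1^2,y_1^2)$, of dimension four, and the tree bound
is five.
\end{example}

\section{The power-sum scheme in every rank}\label{sec:power-sums}

At a general point of a component, the equations separate into
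clusters of $p$ labels and a remainder at the origin. Inside a
cluster, the differences satisfy the equations of rank $p-1$.
Both kinds of factor lie in the range where
Theorem~\ref{thm:intro-trees} is exact. We use the convention
$E_0(K)=K$.

\begin{lemma}[One free cluster]\label{lem:cluster}
There is an algebra isomorphism
\[
 P_p(K)\Big/\Big\langle\sum_{i=1}^pf(z_i):f\in K[X,Y]\Big\rangle
 \cong K[X,Y]\otimes E_{p-1}(K).
\]
\end{lemma}

\begin{proof}
The ideal consists of the sums $\sum_if(z_i)$ with
$f\in P_p(K)[X,Y]$. Translation by $z_p$ is an automorphism of this
polynomial ring. With $z_i'=z_i-z_p$, the ideal is therefore
generated by
\[
 f(0)+\sum_{i<p}f(z_i')\qquad(f\in K[X,Y]).
\]
Constants contribute zero, and the other monomials give the power
sums in $z_1',\ldots,z_{p-1}'$. No condition is imposed on $z_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-power-sums}]
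First assume that $K$ is algebraically closed. By interpolation, a
configuration $(z_1,\ldots,z_n)$ satisfies the power-sum equations
exactly when every nonzero point of $K^2$ occurs with multiplicity
divisible by $p$. The origin then has multiplicity congruent to $b$.

It follows that the support is a union of linear spaces
$L_{\mathcal S}$, indexed by unordered families
$\mathcal S=\{S_1,\ldots,S_k\}$ of disjoint $p$-subsets of $[n]$.
On $L_{\mathcal S}$, the labels of each $S_r$ coincide, and those in
the remaining set $S_0$ are at the origin. These spaces are distinct
and have dimension $2k$. Their number is $n!/(k!(p!)^kb!)$.

Choose $\xi\in L_{\mathcal S}$ at which the block positions
$\zeta_0=0,\zeta_1,\ldots,\zeta_k$ are distinct. Let $I$ be the
power-sum ideal. Let $I'$ be generated by the block sums
$\sum_{i\in S_r}f(z_i)$, for $0\le r\le k$ and $f\in K[X,Y]$,
subject to $f(0)=0$ when $r=0$. Clearly $I\subseteq I'$.

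Fix such a block sum and an integer $M\ge1$. The Chinese remainder
theorem gives $h\in K[X,Y]$ with
\[
 h\equiv f\pmod{\m_{\zeta_r}^M},\qquad
 h\equiv0\pmod{\m_{\zeta_s}^M}\quad(s\ne r).
\]
Then $h(0)=0$, so $\sum_ih(z_i)\in I$. This element agrees with the
block sum modulo $\m_\xi^M$. Since $M$ is arbitrary, Krull's
intersection theorem shows that $I$ and $I'$ agree in the local ring
at $\xi$. They therefore agree at the generic point of
$L_{\mathcal S}$.

Lemma~\ref{lem:cluster} gives
\[
 P_n(K)/I'\cong K[X_1,Y_1,\ldots,X_k,Y_k]
       \otimes E_{p-1}(K)^{\otimes k}\otimes E_b(K).
\]
The factors after the polynomial ring form a local Artinian algebra
with residue field $K$. By Theorem~\ref{thm:intro-trees}, its
dimension is $(p^{p-2})^k(b+1)^{b-1}$. This is the multiplicity.
Each $L_{\mathcal S}$ is a linear space defined over $\F_p$, so the
components and multiplicities are unchanged by field extension.
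The result follows for every $K$.
\end{proof}

\section{Translation and the $p^p$ theorem}\label{sec:translation}

\subsection{Splitting off one label}

For a power $q$ of $p$, the right side of the norm identity in rank
$q$ cannot distinguish the origin from a point whose coordinates
have $q$th power zero. Any label can consequently serve as the
origin.

\begin{theorem}[Translation splitting]\label{thm:splitting}
Let $q>1$ be a power of $p$. The coordinates $z_q$ and
$z_i'=z_i-z_q$, $i<q$, give a bigraded isomorphism
\[
 D_q(K)\cong D_{q-1}(K)\otimes K[x_q,y_q]/(x_q^q,y_q^q).
\]
In particular, the action of $S_{q-1}$ on $D_{q-1}(K)$ extends to an
action of $S_q$ by bigraded algebra automorphisms.
\end{theorem}

\begin{proof}
In any $K$-algebra in which $x_q^q=y_q^q=0$, the Frobenius map gives
$F(\pm z_q)^q=F(0)^q$ for every polynomial $F$.

By \eqref{eq:cayley-hamilton}, this applies to $D_q(K)$. Let $F$
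have indeterminate coefficients, and apply \eqref{eq:norm} to
$F(X-x_q,Y-y_q)$. We obtain
\[
 F(0)\prod_{i<q}F(z_i')=F(-z_q)^q=F(0)^q.
\]
The indeterminate $F(0)$ can be cancelled. Lemma~\ref{lem:norm} then
shows that the $z_i'$ satisfy the relations of $D_{q-1}(K)$.

Conversely, in the displayed tensor product apply the rank-$(q-1)$
identity to $F(X+x_q,Y+y_q)$. It yields
\[
 \prod_{i=1}^qF(z_i)=F(z_q)\,F(z_q)^{q-1}=F(0)^q.
\]
Thus the two quotients of $P_q(K)$ have the same relations.
Finally, the factor $D_{q-1}(K)$ is the subalgebra generated by the
coordinates of all differences $z_i-z_j$, and this subalgebra is
stable under $S_q$.
\end{proof}

\subsection{A tensor model in rank $p$}

Let $V=K[w]/(w^p)$. Multiplication by $w$ and differentiation
generate $\End(V)$. Indeed, after any field extension they take an
arbitrary nonzero vector to a nonzero constant and then to every
monomial, so Burnside's theorem applies. Denote these operators on
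the $i$th factor of $M=V^{\otimes p}$ by $\hat x_i$ and $\hat y_i$.
Put
\[
 v=\sum_{\sigma\in S_p}\sgn(\sigma)\,
       w^{\sigma(1)-1}\otimes\cdots\otimes w^{\sigma(p)-1}.
\]
Let $M_{\le d}$ be spanned by the words of length at most $d$ in the
$\hat x_i,\hat y_i$, applied to $v$. These subspaces are
$S_p$-stable. They exhaust $M$, because the operators generate
$\End(M)$ and $v\ne0$.

\begin{proposition}\label{prop:tensor-model}
There is a graded $S_p$-equivariant surjection
$D_p(K)\otimes\sgn\to\gr M$.
\end{proposition}

\begin{proof}
The commutators of the generating operators are scalars. Hence
$\gr M$ is a $P_p(K)$-module, generated in degree zero by the class
$\bar v$, on which $S_p$ acts by its sign.

Let $f$ be an orbit sum of degree $d>0$. Replace each of its
monomials by the operator with all $\hat x$'s to the left of all
$\hat y$'s. The resulting operator $\hat f$ commutes with $S_p$.
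It therefore preserves the image of $\sum_\sigma\sgn(\sigma)\sigma$
on $M$, which is the line $Kv$. Thus
$\hat fv\in M_{\le0}\subseteq M_{\le d-1}$, and $f\bar v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-translation}]
Theorem~\ref{thm:splitting} and \eqref{eq:torsion} give
$\dim D_q(K)=q^2\dim D_{q-1}(K)\ge q^q$. For $q=p$,
Theorem~\ref{thm:intro-trees} applies in rank $p-1$, giving equality
and the Hilbert series. Both sides of the surjection in
Proposition~\ref{prop:tensor-model} now have dimension $p^p$.
\end{proof}

\section{Frobenius quotients and one-label algebras}
\label{sec:frobenius}

Identifying labels in groups of $q$ maps the coinvariant ideal into
a Frobenius power of the ideal in a smaller rank. These maps detect
every one-label monomial that \eqref{eq:cayley-hamilton} leaves
alive. In this section a power of $p$ may equal one.

\begin{lemma}[Frobenius detection]\label{lem:detection}
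If $\lfloor i/q\rfloor+\lfloor j/q\rfloor<\lfloor n/q\rfloor$ for
some power $q$ of $p$, then $x_1^iy_1^j\ne0$ in $D_n(K)$.
\end{lemma}

\begin{proof}
We may take $K=\F_p$. Put $m=\lfloor n/q\rfloor\ge1$. Let $I$ be
the ideal defining $D_m(K)$, and let $I^{[q]}$ be generated by the
$q$th powers of its elements. Send the first $mq$ labels, in
consecutive groups of $q$, to $z_1,\ldots,z_m$, and send the others
to the origin. For $F$ with indeterminate coefficients,
\[
 \Big(\prod_{r=1}^mF(z_r)\Big)^qF(0)^{n-mq}
       \equiv F(0)^n\pmod{I^{[q]}}.
\]
Lemma~\ref{lem:norm} gives a map $D_n(K)\to P_m(K)/I^{[q]}$.

The ring $P_m(K)$ is free over its subring of $q$th powers, with
basis the monomials whose exponents are all less than $q$.
Consequently
\[
 x_1^iy_1^j\in I^{[q]}\quad\Longleftrightarrow\quad
 x_1^{\lfloor i/q\rfloor}y_1^{\lfloor j/q\rfloor}\in I.
\]
The substitution $y_r=x_r$ maps $D_m(K)$ onto the ordinary
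coinvariant ring. It sends the last monomial to $x_1^d$ with $d<m$.
This is an element of the Artin basis, which is a basis over every
field, so it is nonzero.
\end{proof}

\begin{lemma}[Packing the digits]\label{lem:packing}
If $\lfloor i/q\rfloor+\lfloor j/q\rfloor\ge\lfloor n/q\rfloor$ for
every power $q$ of $p$, then $X^iY^j\in\mathfrak a_n$.
\end{lemma}

\begin{proof}
Write $n=\sum_rn_rp^r$ in base $p$, and take $n_r$ items of size
$p^r$ for each $r$. Place them, in decreasing order of size, into
two bins of capacities $i$ and $j$. When an item of size $q$ is
reached, both loads are multiples of $q$, and their sum is at most
$q(\lfloor n/q\rfloor-1)$. By hypothesis one bin has room for it.

If $k$ is the final load of the first bin, then $k\le i$ and
$n-k\le j$. Each digit of $k$ is at most the corresponding digit of
$n$. Lucas's theorem gives $\binom nk\ne0$ in $K$, so
$X^kY^{n-k}\in\mathfrak a_n$.
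\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-binomial}]
The kernel contains $\mathfrak a_n$ by \eqref{eq:cayley-hamilton}.
It is bigraded, and hence is a monomial ideal of $K[X,Y]$. By
Lemma~\ref{lem:packing}, any monomial outside $\mathfrak a_n$
satisfies the hypothesis of Lemma~\ref{lem:detection}. The kernel is
therefore exactly $\mathfrak a_n$.

Equation~\eqref{eq:cayley-hamilton} also shows that
$x_1^iy_1^j\in\Theta_n$ whenever $i+j\ge n$. Thus
$(X,Y)^n/\mathfrak a_n$ embeds in the image of $\Theta_n\otimes K$,
and \eqref{eq:torsion} gives the inequality.

This quotient vanishes exactly when no $\binom nk$ is divisible by
$p$. By Lucas's theorem, that happens exactly when every digit of
$n$ below the leading one is $p-1$. Equivalently, $n+1=ap^j$ with
$1\le a<p$ and $j\ge0$.
\end{proof}

\appendix
\section{Rank three in characteristic two}\label{app:rank-three}

The pair $(n,p)=(3,2)$ is the first one not covered by
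Theorems~\ref{thm:intro-trees} and~\ref{thm:intro-binomial}. It shows
that $p>n$ is not necessary for Haiman's formula.

\begin{proposition}\label{prop:rank-three}
In characteristic two, $\dim D_3(K)=16$ and $\dim D_4(K)=256$.
\end{proposition}

\begin{proof}
Extend $K$ to contain a primitive cube root of unity $\omega$.
Modulo the linear invariants we can write
\[
 x_i=\omega^iu+\omega^{-i}u',\qquad
 y_i=\omega^iv+\omega^{-i}v'.
\]
The second and third elementary symmetric functions of the
$sx_i+ty_i$ are
\[
 (su+tv)(su'+tv'),\qquad (su+tv)^3+(su'+tv')^3.
\]
Their coefficients give the relations
\[
 uu'=vv'=uv'+vu'=0,\qquad
 u^kv^{3-k}=(u')^k(v')^{3-k}\quad(0\le k\le3).
\]
The quadratic relations kill every cubic monomial containing both a
primed and an unprimed variable. Such a monomial is either divisible
by $uu'$ or $vv'$, or becomes so after one use of $uv'=vu'$.
The cubic relations turn each unmixed quartic monomial into a mixed
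one, so degree four vanishes. The dimensions in degrees $0,1,2,3$
are at most $1,4,7,4$. Their sum is $16$, which is the lower bound
in \eqref{eq:torsion}. Theorem~\ref{thm:splitting} with $q=4$ gives
the second assertion.
\end{proof}

\end{document}
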